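\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Y}{\mathcal Y_n}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbf E}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title{Asymptotic optimality of simulated annealing for the random Euclidean TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that simulated annealing with 2-opt moves and geometric cooling finds a tour of length $(1+o(1))$ times optimal through $n$ random points in a square. It does so within $n^2\log^4n$ steps, from any starting tour. At a fixed temperature we also bound the rate of convergence from both sides: with the best temperature and the worst starting tour, the relative error after $t$ steps is $(\log t)^{-\Theta(1)}$. The lower bound comes from traps which occur by chance throughout the point set.
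\end{abstract}

\maketitle

\section{Introduction}

We prove that simulated annealing solves random instances of the planar Euclidean TSP to asymptotic optimality in polynomial time. Such instances have served as a test case since the method was introduced \cite{KGV,Cerny,BL}, and it performs well on them in experiments \cite{JM}. As far as we know, it was open whether any cooling schedule of polynomial length gives a $(1+\varepsilon)$-approximation for every $\varepsilon>0$.

General convergence theorems such as Hajek's \cite{Hajek} give no polynomial bound. Polynomial guarantees are known for matchings \cite{SH}, planted bisections \cite{JS} and spanning trees \cite{Weg,DRW}. For the TSP, there are results on specially built instances \cite{Meer}, and lower bounds for random edge weights under the assumption that the chain is stationary \cite{MvR}. The closest positive results concern descent algorithms on random points. Chandra, Karloff and Tovey \cite{CKT} showed that 2-optimal tours are within a constant factor of optimal. Cohen-Addad and Mathieu \cite{CM} obtained the factor $1+\varepsilon$ with moves whose size grows as $\varepsilon\to0$. Our moves always exchange two edges.

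Our lower bound builds on the work of Frieze and Pegden \cite{FP}, who showed that if $\mathrm P\ne\mathrm{NP}$, then a large class of simple heuristics are not asymptotically optimal. Their idea, which also underlies \cite{FP0}, is that any finite pattern occurs at linearly many places in a random instance, so that a constant loss at each occurrence adds up to a constant factor. We apply this idea to patterns among the points, which trap the annealing chain. Our upper bound has a loose resemblance to it, in that patterns among the chain's random moves repair the tour.

\bigskip

Let $\Y$ consist of $n$ independent uniform points in $[0,\sqrt n]^2$. Write $L(x)$ for the length of a tour $x$, and $L^*$ for the minimum length. We always have $L^*=O(n)$ \cite{Few}, and $L^*/n$ converges in probability to a positive constant \cite{BHH}.

A \emph{2-opt move} deletes two vertex-disjoint edges of a tour and reconnects it in the only other way. That is, if the edges are traversed as $a\to b$ and $c\to d$, they are replaced by $ac$ and $bd$. Given a starting tour $X_0$ and a \emph{schedule} $\mathbf T=(T_1,\dots,T_t)$ of temperatures, step $s$ of simulated annealing is as follows.
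\begin{enumerate}[label=(\arabic*)]
\item Propose each of the $n(n-3)/2$ possible moves with probability $n^{-2}$. With the remaining probability, do nothing.
\item If the proposed move would change the length by $\Delta$, make it with probability $\min\{1,e^{-\Delta/T_s}\}$.
\end{enumerate}
Call the resulting tour $X_s$. We measure the schedule by
\[
\err(\mathbf T)=\frac1n\,\E\Big[\max_{x}\ \E\big(L(X_t)\mid \Y,\,X_0=x\big)-L^*\Big].
\]
Thus the starting tour may be chosen by an adversary who has seen the points. Throughout, $n$ is sufficiently large, and $c,C$ are positive absolute constants which may change from line to line. Our main result is the following.

\begin{theorem}\label{t.upper}
There is a constant $T_*>0$ such that the following holds for $n^{-1/2}\le T\le T_*$. If $\mathbf T$ is nonincreasing and has at least $e^{T^{-4}}n^2\log^2n$ terms in $[T/2,T]$, then
\[
\err(\mathbf T)\le C\,T\log^2(1/T).
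\]
\end{theorem}

In particular, $O_\varepsilon(n^2\log^2n)$ steps at a suitable constant temperature give error $\varepsilon$. No tuning is needed if we cool geometrically from $\sqrt n$ to $1/n$ over $t\ge n^2\log^4n$ steps. Each halving of the temperature then takes at least $t/(3\log n)$ steps, so the theorem applies with $T=(\frac12\log\log n)^{-1/4}$. By Markov's inequality,
\[
L(X_t)=(1+o(1))L^*\qquad\text{with high probability.}
\]
The exponent $2$ cannot be lowered. A tour of length $O(n)$ uses $\Omega(n)$ of the $O(n)$ pairs at bounded distance, and a step inserts any given pair with probability at most $2n^{-2}$.

Physicists have argued that the excess energy left by annealing a disordered system for time $t$ decays only as a power of $\log t$ \cite{GSL,HF}. We prove such a law for the Metropolis algorithm, that is, for constant schedules. Write $\err(T,t)$ for the error of $t$ steps at temperature $T$.

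\begin{theorem}\label{t.lower}
For $n^3\le t\le e^n$,
\[
c\,(\log t)^{-9}\le\inf_{T>0}\err(T,t)\le C\,(\log t)^{-1/5}.
\]
Moreover, $\err(T,t)\ge c$ whenever $0<T\le c/\log t$.
\end{theorem}

So the factor $e^{T^{-4}}$ in Theorem \ref{t.upper} cannot be replaced by $e^{T^{-o(1)}}$. Like Jerrum's lower bound for cliques \cite{Jerrum}, ours uses a fixed temperature and an unfavorable start. We do not prove a lower bound for general schedules.

\section{Tours and their distributions}

This section collects three elementary facts. The first is the usual shortcutting argument, in a form which keeps prescribed paths intact. Suppose $\Y$ is partitioned into paths, which we call \emph{blocks}. A block with one point is \emph{trivial}.

\begin{fact}\label{f.euler}
Let $\Gamma$ be a finite multigraph whose vertices are points of the plane and include the ends of all the blocks. Suppose that adding an edge between the two ends of each nontrivial block makes $\Gamma$ connected, with all degrees even. Then the blocks can be joined end to end into a tour, by edges whose total length is at most the length of $\Gamma$.
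\end{fact}

\begin{proof}
Follow an Euler circuit. List each nontrivial block when its added edge is traversed, in the direction of traversal, and list each trivial block when it is first visited. Join cyclically consecutive blocks and apply the triangle inequality.
\end{proof}

Now fix the points and an inverse temperature $\beta$. Let $M_\beta$ be the transition matrix of one step at temperature $1/\beta$. It is reversible for the distribution $\pi_\beta(x)\propto e^{-\beta L(x)}$, and $M_\beta(x,x)\ge\frac12$. We write $x\sim y$ if the tours $x,y$ differ by one move, $\mu(h)$ for the mean of a function $h$ under a distribution $\mu$, and $D(\mu\|\pi)=\sum_x\mu(x)\log(\mu(x)/\pi(x))$.

\begin{definition}
Let $\mu$ be a distribution on tours and $f=\mu/\pi_\beta$. For $x\sim y$ put
\[
\cE(x,y)=\min\{\pi_\beta(x),\pi_\beta(y)\}\big(\sqrt{f(x)}-\sqrt{f(y)}\big)^2.
\]
The \emph{dissipation} $\cE=\cE_\beta(\mu)$ is the sum of $\cE(x,y)$ over all unordered pairs $x\sim y$.
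\end{definition}

The next inequality is standard; see Miclo \cite{Miclo}.

\begin{fact}\label{f.entropy}
$D(\mu\|\pi_\beta)-D(\mu M_\beta\|\pi_\beta)\ge n^{-2}\cE$.
\end{fact}

\begin{proof}
If $\nu$ is a probability distribution and $h\ge0$ has $\nu(h)=1$, then Jensen's inequality gives $\nu(h\log h)\ge-2\log\nu(\sqrt h)\ge1-\nu(\sqrt h)^2$. By homogeneity,
\[
\nu(f\log f)-\nu(f)\log\nu(f)\ge\operatorname{Var}_\nu(\sqrt f).
\]
Take $\nu=M_\beta(x,\cdot)$ and average over $x$ with weights $\pi_\beta(x)$. By reversibility, the left side becomes $D(\mu\|\pi_\beta)-D(\mu M_\beta\|\pi_\beta)$. The right side is at least
\[
\sum_x\pi_\beta(x)M_\beta(x,x)\sum_{y\sim x}M_\beta(x,y)\big(\sqrt{f(x)}-\sqrt{f(y)}\big)^2\ge n^{-2}\cE.\qedhere
\]
\end{proof}

When the dissipation is small, a tour is unlikely if some short sequence of moves improves it, even if those moves first make it longer.

\begin{fact}\label{f.path}
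Let $x_0\sim x_1\sim\dots\sim x_j$. Suppose that $L(x_i)\le L(x_0)+B$ for all $i$, and that $L(x_j)\le L(x_0)-g$. Then
\[
\mu(x_0)\le2e^{-\beta g}\mu(x_j)+2je^{\beta B}\sum_{i=1}^j\cE(x_{i-1},x_i).
\]
\end{fact}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
f(x_0)\le2f(x_j)+2j\sum_{i=1}^j\big(\sqrt{f(x_{i-1})}-\sqrt{f(x_i)}\big)^2.
\]
Multiply by $\pi_\beta(x_0)$, which is at most $e^{-\beta g}\pi_\beta(x_j)$ and at most $e^{\beta B}\pi_\beta(x_i)$ for every $i$.
\end{proof}

\section{Proof outline}

We describe both arguments before giving the details. Cut the plane into squares of large constant side, as in Karp's algorithm \cite{Karp}. A tour of length $L^*+\varepsilon n$ either has many long edges, or can be improved inside linearly many of the squares. Each improvement takes a bounded sequence of moves, and the chain attempts every such sequence at a positive rate. So we expect linearly many repairs, each with a constant gain.

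We cannot simply add up these gains, since the chain also makes moves which undo them. Instead we use Fact \ref{f.path} to show that improvable squares contribute to the dissipation, and that the contributions of different squares add. By Fact \ref{f.entropy}, the free energy then falls at a definite rate until the tour is nearly optimal. No bound on the mixing time is needed. This use of free energy goes back to Holley \cite{Holley} for lattice spin systems. It was developed as a tool for slowly mixing algorithms by Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW}.

For the lower bound we follow the layered construction of \cite{FP}, in which a configuration where the algorithm errs is surrounded by points that control how the tour enters it. Our inner layer is a suboptimal path on five points. Our outer layer is a double ring. In \cite{FP} it suffices that one of several copies is entered correctly. Here the outside of the tour keeps changing, so we need the ring to protect each individual copy. At low temperatures the chain stays in all these traps. At higher temperatures it falls into smaller traps of the same shape.

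\section{Asymptotic length of annealed tours}

Fix $T$ as in Theorem \ref{t.upper}, with $T_*$ sufficiently small, and put
\[
\ell=\frac1{20\,T\log(1/T)},\quad K=4\ell^2,\quad B=6\ell^3,\quad N=(K+1)^{2K},\quad A=e^{T^{-4}/2}.
\]
Then $\ell$ is large and $\ell\le\sqrt n$. Let $\beta\in[1/T,2/T]$. We have $\log N\le16\ell^2\log(1/T)$, $\beta\ell\ge20\ell^2\log(1/T)$ and $\beta B=O(T^{-4}/\log^3(1/T))$. Hence
\begin{equation}\label{e.const}
2BNe^{-\beta\ell}\le\ell,\qquad 4KBNe^{\beta B}\le A.
\end{equation}
In the next three subsections, $\mu$ is an arbitrary distribution on tours.

\subsection{Repairing a square}

Let $Q$ be a square of side $\ell$ containing $n_Q$ points of $\Y$, none on its boundary. An edge is \emph{inner} if both its ends lie in $Q$. Two tours are \emph{$Q$-equivalent} if they differ only in inner edges. Let $g_Q(x)$ be the amount by which $L(x)$ exceeds the length of the shortest tour $Q$-equivalent to $x$. A tour has at most $n_Q$ inner edges, so
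\begin{equation}\label{e.crude}
g_Q\le\sqrt2\,\ell\,n_Q.
\end{equation}
Let $\cE_Q$ be the sum of $\cE(x,y)$ over the $Q$-equivalent pairs $x\sim y$.

\begin{lemma}\label{l.repair}
If $n_Q\le K$, then $\mu(g_Q)\le2\ell+A\,\cE_Q$.
\end{lemma}

\begin{proof}
Within its equivalence class, a tour is determined by the inner neighbors of each point of $Q$. So a class has at most $N$ tours. By \eqref{e.crude}, their lengths differ by at most $B$.

We claim that two distinct tours $x,y$ in a class are joined by at most $2K$ moves within the class. Deleting the inner edges leaves the same blocks in both tours. There are at most $K$ blocks, and their ends lie in $Q$. Hold one block fixed, and bring the others into the order of $y$ one at a time. For each block, one reversal of a run of consecutive blocks puts it in position, and a second reversal corrects its orientation if necessary. Each reversal either leaves the tour unchanged or is a 2-opt move exchanging inner edges. This proves the claim.

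For each $x$ with $g_Q(x)\ge\ell$, choose such a sequence, without repeated tours, from $x$ to a shortest tour in its class. Apply Fact \ref{f.path} and sum over $x$. Every tour, and every pair of neighboring tours, occurs in at most $N$ of the sequences. Therefore
\[
\mu\{x:g_Q(x)\ge\ell\}\le2Ne^{-\beta\ell}+4KNe^{\beta B}\cE_Q.
\]
Since $g_Q\le B$, the lemma follows from \eqref{e.const}.
\end{proof}

We next compare the repaired tour with an optimal tour $x^*$, by a patching argument of the kind used in \cite{Karp,CM}. Let $L_Q^*$ be the length of the part of the curve $x^*$ which lies in $Q$. Let $I_Q(x)$ be the total length of the inner edges of $x$, and $J_Q(x)$ the total length of its edges with exactly one end in $Q$.

\begin{lemma}\label{l.patch}
For every tour $x$, we have $I_Q(x)\le g_Q(x)+L^*_Q+J_Q(x)+12\ell$.
\end{lemma}

\begin{proof}
We may assume that $x$ has an inner edge. There is a closed walk through the points in $Q$ of length at most $L_Q^*+8\ell$. This is clear if $x^*$ lies inside $Q$. Otherwise take the pieces of $x^*$ inside $Q$, the boundary of $Q$, and a second copy of alternate boundary arcs between the ends of the pieces. These form a connected graph with even degrees.

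Delete the inner edges of $x$ to obtain blocks. A nontrivial block begins and ends with two distinct edges, each with exactly one end in $Q$. Join each end of the block to the boundary of $Q$ along the corresponding edge. These segments have total length at most $J_Q(x)$, and their number is even. Pair up their boundary ends by arcs of total length at most $4\ell$.

Let $\Gamma$ consist of the closed walk, the segments and the arcs. Fact \ref{f.euler} gives a tour $y$ which is $Q$-equivalent to $x$ and has $I_Q(y)\le L_Q^*+J_Q(x)+12\ell$. Finally, $I_Q(x)-I_Q(y)\le g_Q(x)$.
\end{proof}

\subsection{Long edges}

The edges which run between squares will be controlled by
\[
\Lambda(x)=\sum_{e\in x}|e|\min\{1,2|e|/\ell\}.
\]
Let $k$ range over the powers of two in $[1,\sqrt{2n}]$; there are at most $\log n$ of them. Let $R_k$ be the number of pairs of points of $\Y$ at distance less than $2k$, so that $\E R_k\le Ck^2n$. The next lemma adapts the packing argument of \cite{CKT} to positive temperature.

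\begin{lemma}\label{l.long}
$\displaystyle\mu(\Lambda)\le C\Big(\frac{n\log\ell}{\ell}+\sum_k\sqrt{ne^{-k/T}R_k}+\ell\,\cE\log n\Big)$.
\end{lemma}

\begin{proof}
Let $N_k(x)$ count the edges of $x$ with length in $[k,2k)$. Orient $x$, and divide the plane into cells of side $k/4$. The \emph{type} of such an edge is the ordered pair of cells containing its tail and its head. There are at most $Cn/k^2$ types.

Let $Z_k(x)$ count the unordered pairs of these edges which have the same type. The Cauchy--Schwarz inequality gives $N_k^2\le(Cn/k^2)(2Z_k+N_k)$, and hence
\[
kN_k\le Cn/k+C\sqrt{nZ_k}.
\]
Edges shorter than $1$ contribute at most $2n/\ell$ to $\Lambda$. It follows that
\begin{equation}\label{e.Lambda}
\Lambda\le\frac{2n}\ell+\sum_k2kN_k\min\{1,4k/\ell\}\le\frac{Cn\log\ell}{\ell}+C\sum_k\sqrt{nZ_k}.
\end{equation}

Two edges of the same type are vertex-disjoint. The move which deletes them inserts two edges shorter than $k/2$, so it gives a tour $y$ with $L(y)\le L(x)-k$.Given $y$, the tour $x$ is recovered by a move which inserts an edge shorter than $2k$. At most two moves from $y$ insert any given edge, so there are at most $2R_k$ choices for $x$. Fact \ref{f.path}, with $j=1$ and $B=0$, now gives
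\[
\mu(Z_k)\le4e^{-k/T}R_k+2\cE_k,
\]
where $\cE_k$ is the sum of $\cE(x,y)$ over the pairs $x\sim y$ just considered. Such a pair determines $k$, so $\sum_k\cE_k\le\cE$. Consequently
\[
\sum_k\sqrt{n\cE_k}\le\sqrt{n\,\cE\log n}\le n/\ell+\ell\,\cE\log n.
\]
Take means in \eqref{e.Lambda}, using $\mu(\sqrt{Z_k})\le\sqrt{\mu(Z_k)}$.
\end{proof}

\subsection{Summing over squares}

We can now bound the mean length of any distribution by its dissipation.

\begin{lemma}\label{l.main}
There is a random variable $U\ge0$, depending only on $\Y$ and $T$, such that $\E U\le CnT\log^2(1/T)$ and, for all $\beta\in[1/T,2/T]$ and all $\mu$,
\[
\mu(L)\le L^*+U+CA\,\cE_\beta(\mu)\log n.
\]
\end{lemma}

\begin{proof}
Take a grid of squares of side $\ell$, shifted by a uniformly random vector in $[0,\ell)^2$. At most $9n/\ell^2$ of its squares meet $[0,\sqrt n]^2$, and all sums below are over these squares. Let $J(x)$ be the total length of the edges of $x$ whose ends lie in different squares. Then $\sum_QJ_Q=2J$, and the average of $J$ over the shift is at most $\Lambda$. Summing Lemma \ref{l.patch} gives
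\[
L=\sum_QI_Q+J\le L^*+3J+\frac{108n}\ell+\sum_Qg_Q.
\]
Take means under $\mu$. Apply Lemma \ref{l.repair} when $n_Q\le K$, and \eqref{e.crude} otherwise. A pair $x\sim y$ is $Q$-equivalent for at most one $Q$, so $\sum_Q\cE_Q\le\cE$. Averaging over the shift and applying Lemma \ref{l.long} gives the stated inequality, with
\[
U=C\Big(\frac{n\log\ell}\ell+\sum_k\sqrt{ne^{-k/T}R_k}+\ell\ \E_{\mathrm{shift}}\sum_Qn_Q\mathbf 1_{\{n_Q>K\}}\Big).
\]

The first term is $O(nT\log^2(1/T))$. The second has expectation at most $Cn\sum_kke^{-k/(2T)}=O(nT)$. For the third, $n_Q$ is binomial with mean and variance at most $\ell^2$, and
\[
n_Q\mathbf 1_{\{n_Q>K\}}\le(n_Q-\E n_Q)^2/\ell^2.
\]
So the third term has expectation $O(n/\ell)$.
\end{proof}

\subsection*{Proof of Theorem \ref{t.upper}}

We need a form of the free energy which decreases both when the chain takes a step and when the temperature is lowered. For $\beta>1$, put
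\[
G_\beta(\mu)=\mu(L)+\frac{D(\mu\|\pi_1)}{\beta-1}.
\]
This is at least $\mu(L)$, and it is nonincreasing in $\beta$. The difference between $(\beta-1)G_\beta(\mu)$ and $D(\mu\|\pi_\beta)$ does not depend on $\mu$. So Fact \ref{f.entropy} gives
\begin{equation}\label{e.drop}
G_\beta(\mu M_\beta)\le G_\beta(\mu)-\frac{\cE_\beta(\mu)}{\beta n^2}.
\end{equation}

Let $Z=\sum_xe^{-L(x)}$ and $V=\log(1+Z)$. Since $\int_{\mathbb R^2}e^{-|z|}\,dz=2\pi$, we have
\[
\E Z\le(n-1)!\,(2\pi/n)^{n-1}\le(2\pi)^{n-1},
\]
and so $\E V\le2n$. Entropy is nonnegative, so $D(\mu\|\pi_1)\le\mu(L)+V$. For $\beta\in[1/T,2/T]$ we have $1/(\beta-1)\le2T$, and therefore
\begin{equation}\label{e.G}
G_\beta(\mu)\le(1+2T)\mu(L)+2TV\le W+CA\,\cE_\beta(\mu)\log n.
\end{equation}
Here we used Lemma \ref{l.main} and put $W=(1+2T)(L^*+U)+2TV$. Combining \eqref{e.drop} and \eqref{e.G},
\begin{equation}\label{e.contract}
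G_\beta(\mu M_\beta)-W\le(1-\lambda)\big(G_\beta(\mu)-W\big),\qquad\lambda=\frac{cT}{An^2\log n}.
\end{equation}

Fix any starting tour. Let $\mu_s$ be the law of $X_s$ given the points, and let $\beta_s=1/T_s$. The steps with $T_s\in[T/2,T]$ are consecutive, and there are $S\ge A^2n^2\log^2n$ of them. Before the first of these steps, $G-W\le3n^{3/2}$, by the first inequality in \eqref{e.G} and the bound $L\le\sqrt2\,n^{3/2}$.

Since $\lambda S\ge cTA\log n\ge2\log n$, iterating \eqref{e.contract} shows that $G_{\beta_s}(\mu_s)\le W+1$ after the last of these steps. By \eqref{e.drop} and monotonicity in $\beta$, this remains true at all later steps. Thus $\mu_t(L)\le W+1$. The variable $W$ does not depend on the starting tour, and
\[
\E(W+1-L^*)\le CnT\log^2(1/T).\qed
\]

\section{Traps}

We now construct the configurations used for Theorem \ref{t.lower}, beginning with the inner layer.

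\subsection{The set $\mathcal P$}

Let $\mathcal P$ consist of the five points
\[
p_1=(0,12),\quad p_2=(9,0),\quad p_3=(0,-12),\quad p_4=(14,-12),\quad p_5=(14,12).
\]
The path $p_1p_2p_3p_4p_5$ has length $68$. The path $p_1p_3p_4p_2p_5$ has the same ends and has length $64$.

However, no single move improves the first path if it is entered and left from directly above. To see this, let $p_0$ and $p_6$ be points at infinity in the upward direction, so that lowering the finite end of an edge by $h$ lengthens that edge by $h$. Let $e_i=p_ip_{i+1}$. The move deleting $e_i$ and $e_j$ inserts $p_ip_j$ and $p_{i+1}p_{j+1}$. With $\delta=\sqrt{772}>27.7$, the changes in length are
\begin{equation}\label{e.table}
\begin{array}{c|ccccccccc}
ij&02&03&04&13&14&15&24&25&35\\ \hline
\Delta&21&10+\delta&14&8&\delta-26&11&\delta-26&22&10+\delta
\end{array}
\end{equation}
These are all the moves which delete one of $e_1,\dots,e_4$, and each has $\Delta>1.7$.

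\subsection{The set $\mathcal R$}

Let $m$ be a large constant. For $i\in\mathbb Z/m\mathbb Z$ put
\[
z_i=\big(\cos\tfrac{2\pi i}m,\ \sin\tfrac{2\pi i}m\big),\qquad z_i'=(1+\kappa)z_i,\qquad\text{where }\kappa=|z_1-z_0|.
\]
The \emph{ring} $\mathcal R$ consists of these $2m$ points. They are at least $\kappa$ apart, and $m\kappa\le2\pi$. Put $p=(0,\frac12)$ and $r_0=\kappa^2$. The constants implicit in $O(\cdot)$ below do not depend on $m$.

\begin{definition}
Let $0<r\le r_0$. An \emph{$r$-copy} is a set of $2m+5$ points of $\Y$ which, after a translation of the plane, satisfies the following.
\begin{enumerate}[label=(\alph*)]
\item It has one point within $\kappa^2$ of each point of $\mathcal R$.
\item Its other points $q_1,\dots,q_5$ satisfy $|q_i-(p+rp_i)|\le r/100$.
\item No further point of $\Y$ lies within distance $10$ of the origin.
\end{enumerate}
We fix one such translation and labelling for each copy. The points $q_i$ form its \emph{core}, and the path $q_1q_2q_3q_4q_5$ is its \emph{trap}.
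\end{definition}

A copy lies within distance $2$ of its origin, so (c) implies that distinct copies are disjoint. Replacing a trap by the path $q_1q_3q_4q_2q_5$ saves at least $3r$, and this can be done in all copies at once. Hence
\begin{equation}\label{e.loss}
L(x)\ge L^*+3r\cdot\#\{r\text{-copies whose trap is contained in }x\}.
\end{equation}

The next lemma is the counting lemma of \cite{FP0,FP}, in expectation and with the dependence on $r$ made explicit. Its constant depends on $m$, which will be fixed once and for all.

\begin{lemma}\label{l.count}
The number $\zeta_r$ of $r$-copies satisfies $\E\zeta_r\ge c\,r^8n$.
\end{lemma}

\begin{proof}
Choose $\Omega(n)$ disjoint discs of radius $11$ in $[0,\sqrt n]^2$. With probability at least $c$, a given disc contains exactly $2m+5$ points, and these are then independent and uniform in the disc. With probability at least $c$, the first of them equals $o+p+rp_1$ for some $o$ within distance $1$ of the center. Take $o$ as the origin. Each of the next four points satisfies (b) with probability at least $cr^2$. The remaining points satisfy (a) with probability at least $c$. Condition (c) then holds automatically.
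\end{proof}

\subsection{Regular tours}

The ring is there to enforce the following behavior.

\begin{definition}
A tour is \emph{regular} at a copy if:
\begin{enumerate}[label=R\arabic*]
\item The five core points are consecutive on the tour.
\item The two edges leaving the core, directed away from it, are within angle $10^{-3}$ of the upward vertical.
\item Every edge $ab$ with no end in the core has $|a-p|+|p-b|-|a-b|\ge\frac1{10}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l.regular}
There are constants $\gamma>0$ and $m$ with the following property. If a tour $x$ is not regular at some $r$-copy, then there is a tour $y$ with $L(y)\le L(x)-\gamma$ which omits at most $4m+10$ edges of $x$, and which contains every trap of an $r$-copy that $x$ contains.
\end{lemma}

\begin{proof}
For a unit vector $\theta$, let $\rho(\theta)$ be the distance from $p$ to the unit circle in direction $\theta$. Then $\rho\ge\frac12$, with equality only for the upward vertical. Choose $\gamma\in(0,\frac1{100})$ so that $\rho(\theta)\ge\frac12+2\gamma$ whenever $\theta$ makes an angle of at least $10^{-3}$ with the upward vertical. Take $m$ so large that all the terms $O(\kappa)$ below are smaller than $\gamma/10$.

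Use the coordinates of the copy. Suppose that $x$ passes through the copy $j$ times, so that $2j$ edges leave it.

\smallskip\noindent\textbf{Case 1:} $j\ge7$. Orient $x$. Among the edges directed out of the copy there are two, $a\to b$ and $a'\to b'$, such that $b$ and $b'$ subtend an angle of at most $2\pi/7$ at the origin. If $|b|\ge|b'|$, then $|b-b'|\le|b|$. The move on these two edges therefore saves at least
\[
(|b|-2)+(|b'|-2)-4-|b|\ge2.
\]
It deletes no edge of a trap.

\smallskip\noindent\textbf{Case 2:} $j\le6$, and R1 or R2 fails. Let $b_1,\dots,b_{2j}$ be the outside ends of the edges leaving the copy, and put $d_i=|b_i|-1$. Let $F$ be the total length of the edges of $x$ which meet the copy.

At most $2j+10\le22$ edges join a ring point to a point not on the ring. So at least $2m-11$ edges join two ring points, and these have total length at least $2m\kappa-O(\kappa)$. An edge from $b_i$ to the ring has length at least $d_i-O(\kappa)$. An edge leaving the core in direction $\theta$ has length at least $\rho(\theta)-O(\kappa)$ if it ends on the ring, and at least $\rho(\theta)+d_i-O(\kappa)$ if it ends at $b_i$.

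If R1 fails, at least four edges leave the core. If R2 fails, one of the edges leaving it has $\rho(\theta)\ge\frac12+2\gamma$. In either case,
\begin{equation}\label{e.F}
F\ge\sum_id_i+2m\kappa+1+2\gamma-O(\kappa).
\end{equation}

We now rebuild the tour using Fact \ref{f.euler}. The blocks are the $j$ paths of $x$ outside the copy, the trap, and the individual ring points. We compute lengths as though the ring points were exactly those of $\mathcal R$. This causes an error of $O(m\kappa^2)=O(\kappa)$.

Join each $b_i$ to the nearest of the points $z_h$, and join both ends of the trap to the point $z_h$ nearest to $(0,1)$. These $2j+2$ edges have total length at most $\sum_id_i+1+O(\kappa)$. Their ends divide the ring into at most $13$ arcs.

The ring points of the arc from $z_h$ to $z_{h+s}$ can be covered in two ways. We can use \emph{one} walk from $z_h$ to $z_{h+s}$, zigzagging between the two circles. Or we can use \emph{two} such walks, one along each circle. Either way, the length is at most $2s\kappa(1+\kappa)+2\kappa$.

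Go around the ring, switching between these two ways exactly at the points where an odd number of the $2j+2$ edges are attached. There is an even number of such points, so this is consistent. The resulting multigraph satisfies the hypotheses of Fact \ref{f.euler}. We obtain a tour $y$ which contains the trap and all edges of $x$ that avoid the copy. Its other edges, together with the trap, have total length at most
\[
\sum_id_i+2m\kappa+1+O(\kappa).
\]
By \eqref{e.F}, $L(y)\le L(x)-\gamma$. At most $2(2m+5)$ edges of $x$ meet the copy, so $y$ is as required.

\smallskip\noindent\textbf{Case 3:} R1 and R2 hold, and R3 fails for an edge $ab$. Let $u,w$ be the two tour neighbors of the core. They are at distance at least $0.49$ from $p$, and they subtend an angle of at most $0.01$ at $p$. Hence
\[
|u-p|+|p-w|-|u-w|\ge1.99\min\{|u-p|,|w-p|\}\ge0.9.
\]
Remove the core, join $u$ to $w$, and insert the trap between $a$ and $b$. This omits at most seven edges and saves at least $0.9-0.1-O(r)\ge\gamma$. The edge $ab$ does not belong to another trap, since the other copies lie at distance at least $10$ from the origin.
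\end{proof}

\begin{lemma}\label{l.rigid}
Suppose that $x$ is regular at an $r$-copy and contains its trap. Then every move which deletes an edge of this trap lengthens $x$ by at least $r$.
\end{lemma}

\begin{proof}
If the other deleted edge has no end in the core, then R3 gives an increase of at least $\frac1{10}-O(r)\ge r$.

Otherwise the move is one of those in \eqref{e.table}. Suppose that it replaces an edge $q_iu$ leaving the core by $q_ju$. If $\theta$ is the direction from $q_i$ to $u$, then
\[
|u-q_j|-|u-q_i|\ge\theta\cdot(q_i-q_j).
\]
By R2, the right side differs from the difference of heights by at most $0.03r$. The displacements allowed in the definition of a copy cause a further error of at most $0.08r$ in the whole move. So the increase is at least $(1.7-0.11)r$.
\end{proof}

\subsection*{Proof of Theorem \ref{t.lower}}

For the upper bound, take $T=(4/\log t)^{1/4}$. Then $n^{-1/2}\le T\le T_*$, and $e^{T^{-4}}n^2\log^2n=t^{1/4}n^2\log^2n\le t$. Theorem \ref{t.upper} gives $\err(T,t)\le C(\log t)^{-1/5}$.

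For the lower bounds, fix the points. Let $\Omega'$ be either the set of all tours, or the set of tours which contain the traps of all the $r$-copies. The latter is nonempty because the traps are disjoint. Let $\pi'$ be $\pi_{1/T}$ conditioned on $\Omega'$.

The map $x\mapsto y$ of Lemma \ref{l.regular} preserves $\Omega'$. It is at most $n^{C}$-to-one, because it changes a bounded number of edges. So for each $r$-copy,
\begin{equation}\label{e.irregular}
\pi'\{x:x\text{ is not regular at the copy}\}\le n^{C}e^{-\gamma/T}.
\end{equation}
Since $t\ge n$, we can choose $\tau=c/\log t\le r_0$ so that
\begin{equation}\label{e.tau}
n^Ce^{-\gamma/\tau}+e^{-r_0/\tau}\le t^{-3}.
\end{equation}
It suffices to analyze a random starting tour, since some fixed starting tour does at least as badly as the average.

\smallskip\noindent\textbf{Case 1:} $T\le\tau$. Let $\Omega'$ be the set of tours containing the traps of all the $r_0$-copies, and draw $X_0$ from $\pi'$. Consider the modified chain which rejects every move out of $\Omega'$. It is reversible for $\pi'$, so it has law $\pi'$ at every step. It agrees with the original chain until the first such rejection.

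By \eqref{e.irregular}, \eqref{e.tau} and Lemma \ref{l.rigid}, the probability that a given step would break a given trap is at most $t^{-3}$. There are at most $n$ traps. So with probability at least $1-nt^{-2}\ge\frac12$, the original chain is still in $\Omega'$ at time $t$. By \eqref{e.loss} and Lemma \ref{l.count},
\[
\err(T,t)\ge\frac{3r_0\,\E\zeta_{r_0}}{2n}\ge c.
\]

\smallskip\noindent\textbf{Case 2:} $T\ge\tau$. Draw $X_0$ from $\pi_{1/T}$, so that $X_t$ has the same law. The derivative of $\pi_\beta(L)$ in $\beta$ is $-\operatorname{Var}_{\pi_\beta}(L)\le0$. It is therefore enough to bound $\pi_{1/\tau}(L)$ from below.

Consider a $\tau$-copy. By \eqref{e.irregular} and \eqref{e.tau}, its core points are consecutive with $\pi_{1/\tau}$-probability at least $\frac12$. Group the tours in which they are consecutive into classes of $120$, which differ only in the order of the five core points. The core has diameter less than $29\tau$, so lengths within a class differ by less than $200\tau$. Each class has a member containing the trap. Hence the trap is present with probability at least $e^{-200}/240$. By \eqref{e.loss} and Lemma \ref{l.count},
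\[
\err(T,t)\ge\frac{c\,\tau\,\E\zeta_\tau}{n}\ge c\,\tau^9\ge c\,(\log t)^{-9}.\qed
\]

\section{Further work}

We have not tried to optimize the exponents in Theorem \ref{t.lower}, and it would be interesting to know the true one. The main case left open is a lower bound for arbitrary schedules. Does every nonincreasing schedule of length $t$, started from a uniformly random tour, leave a relative error of at least $(\log t)^{-C}$?

\end{document}
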